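\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amssymb,mathtools,fullpage,hyperref}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\theoremstyle{remark}
\newtheorem{rema}[theo]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathbb D}
\newcommand{\E}{\mathbb E}
\newcommand{\LF}{\mathrm{LF}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cX}{\mathcal X}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Semiclassical Liouville Theory: the spectrum line]{Semiclassical limit of analytically continued Liouville Theory: the spectrum line and complex saddles}
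\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the semiclassical limit of Liouville correlation functions on the sphere with heavy weights on the spectrum line $Q+i\R$, where the path integral is not a positive measure. For any number of insertions, all positions and all momenta, the limit is the Liouville action of a hyperbolic surface with geodesic boundary, as predicted by Seiberg and by Hadasz and Jask\'olski. The convergence extends to a complex neighborhood in which the correlation functions have no zeros. In the whole complexified Seiberg region we prove a subsequential form of the proposal of Harlow, Maltz and Witten: outside a closed null set of complex weights and complexified positions, a single complex solution of the Liouville equation governs the limit. The proofs combine a Bessel inequality with a blow-up analysis of the BPZ equations.
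\end{abstract}
\keywords{Liouville Conformal Field Theory, Analytic Continuation, Semiclassical Limit, Gaussian Multiplicative Chaos, Grafting.}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
David, Kupiainen, Rhodes and Vargas \cite{DKRV} constructed the correlation functions $\langle\prod_{j=1}^nV_{\alpha_j}(z_j)\rangle$ of Liouville Conformal Field Theory from the Gaussian Free Field (GFF) and Gaussian Multiplicative Chaos (GMC). Their weights are real and obey the Seiberg bounds $\alpha_j<Q$ and $\sum\alpha_j>2Q$, where $Q=\frac2\gamma+\frac\gamma2$. The states of the theory, however, have weights in $Q+i\R$, and these are reached only by analytic continuation. Harlow, Maltz and Witten \cite{HMW} asked whether the continued functions still behave like a path integral, that is, whether they are governed as $\gamma\to0$ by critical points of the Liouville action. They tested this on the DOZZ formula for three points. This article treats any number of points.

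\subsection{Main results}
Fix $n\geq3$ and put
\begin{equation}\label{eq:param}
\hbar=\frac{\gamma^2}4,\qquad \alpha_j=Q-\frac2\gamma\theta_j,\qquad \pi\mu\frac{\Gamma(\hbar)}{\Gamma(1-\hbar)}=\frac1{4\hbar^2},\qquad N(\theta)=(2\hbar)^{\theta/\hbar}\,\Gamma(1+\theta)\,\Gamma(\theta/\hbar).
\end{equation}
The choice of the cosmological constant $\mu\sim1/(4\pi\hbar)$ normalizes the classical curvature to $-1$, and the factor $N$ removes the reflection coefficient. We study
\[
Z(\theta,z)=\prod_jN(\theta_j)\,\Big\langle\prod_jV_{\alpha_j}(z_j)\Big\rangle,\qquad
Y(w;\theta,z)=\prod_jN(\theta_j)\,\Big\langle V_{-\gamma/2}(w)\prod_jV_{\alpha_j}(z_j)\Big\rangle .
\]
Both continue to functions that are even in each $\theta_j$ and holomorphic in the tube
\[
\cT=\Big\{\theta\in\C^n:\ \sum_j|\Re\theta_j|<n-2\Big\}.
\]
Let $\mathrm{Conf}$ be the set of $n$-tuples of distinct points of $\C$, and let $\cX=\cT\times\mathrm{Conf}$. We write $\theta=ip$ and use the coordinates $x=(p,\Re z,\Im z)$. All $d=3n$ coordinates may become complex, and then $\bar z_j$ is replaced by an independent variable $\tilde z_j$. The real points $\cX_\R=\R^n\times\mathrm{Conf}$ are the configurations with all weights on the spectrum line.

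For $p\in[0,\infty)^n$ and $z\in\mathrm{Conf}$, a theorem of Mondello \cite[Theorem 5.4]{Mo} gives a unique conformal metric $e^\varphi|dw|^2$ on $\widehat\C\setminus\{z_j\}$ of the following form. It consists of a hyperbolic surface $\Sigma$ with geodesic boundaries of lengths $2\pi p_j$, with a flat half-infinite cylinder ending at $z_j$ attached to the $j$-th boundary. If $p_j=0$, there is a cusp at $z_j$ instead. We call it the \emph{grafted metric}. Write $\varphi=-4\log|w|+2\kappa+o(1)$ at infinity. When all $p_j>0$, its Liouville action is
\begin{equation}\label{eq:action}
S(p,z)=\operatorname*{f.p.}_{\epsilon\to0}\ \frac1{16\pi}\int_{|w-z_j|>\epsilon,\ |w|<1/\epsilon}\big(|\nabla\varphi|^2+4e^\varphi\big)d^2w+2\kappa+\sum_j\Big(\frac\pi2p_j-\log p_j\Big),
\end{equation}
where the finite part discards a multiple of $\log\epsilon$. We will see that $S$ extends to a real analytic function on $\cX_\R$, even in each $p_j$. We will also see that $e^{-\varphi/2}$ continues from $\Sigma$ to a real analytic function $\psi$ on $\C\setminus\{z_j\}$.

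\begin{theo}[Main theorem]\label{th:main}
There is a neighborhood $\mathcal V$ of $\cX_\R$ in $\C^d$, independent of $\gamma$, to which $S$ extends holomorphically and which has the following property. On each compact subset of $\mathcal V$, for small $\gamma$ the function $Z$ is holomorphic without zeros and is positive at real points, and uniformly
\[
\hbar\log|Z|\longrightarrow-\Re S,\qquad \hbar\,\frac{dZ}Z\longrightarrow-dS\qquad(\gamma\to0).
\]
On $\cX_\R$ we also have $Y(w)/Z\to\psi(w)$, locally uniformly in $w\in\C\setminus\{z_j\}$.
\end{theo}

The function $\psi$ changes sign infinitely often in each cylinder, although $V_{-\gamma/2}$ is a positive observable. So for small $\gamma$ no positive measure on fields represents these correlation functions.

For general $\theta$, a \emph{saddle} is a single-valued complex solution of
\begin{equation}\label{eq:liouville}
\psi\,\partial\bar\partial\psi-\partial\psi\,\bar\partial\psi=-\tfrac14,\qquad
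\psi\approx\frac{e^{\tau_j}|w-z_j|^{1-\theta_j}-e^{-\tau_j}|w-z_j|^{1+\theta_j}}{2\theta_j}\quad\text{near }z_j ;
\end{equation}
see Definition~\ref{def:saddle}. This is the Liouville equation $\Delta\varphi=2e^\varphi$ for $\varphi=-2\log\psi$. Zeros of $\psi$ are allowed, as in \cite{HMW}. Let the accessory parameters $b_j,\tilde b_j$ be the residues of $-\partial^2\psi/\psi$ and $-\bar\partial^2\psi/\psi$, and define $\xi\in\C^d$ by
\begin{equation}\label{eq:xi}
\xi\cdot dx=\sum_j\big(\tau_j\,d\theta_j+b_j\,dz_j+\tilde b_j\,d\tilde z_j\big).
\end{equation}
An \emph{action} of a holomorphic family of saddles is a primitive of $-\xi\cdot dx$. These Hamilton--Jacobi relations are the usual way of computing the Liouville action \cite{ZZ,HMW}. We call $x$ \emph{non-resonant} if no $\theta_j$ is a nonzero integer.

\begin{theo}[Complex saddles]\label{th:complex}
There is a connected neighborhood $\cU$ of $\cX$ in $\C^d$ such that every sequence $\gamma\to0$ has a subsequence along which $\hbar\log|Z|$ converges in $L^1_{loc}(\cU)$ to a plurisubharmonic function $u$, and the following hold.
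\begin{enumerate}
\item Every point outside a closed Lebesgue null subset of $\cU$ has a neighborhood carrying a holomorphic family of simple (that is, nondegenerate) saddles $\psi_x$ with an action $S_*$. On this neighborhood $Z$ eventually has no zeros, and uniformly in $x$,
\[
\hbar\log|Z|\longrightarrow-\Re S_*,\qquad Y/Z\longrightarrow\psi_x .
\]
\item Let $q$ be a real polynomial on $\cX$. If $u|_\cX-q$ has a finite local maximum at a non-resonant point $x_0$, then $dq(x_0)=\Re(\xi\cdot dx)|_\cX$ for some saddle over $x_0$.
\end{enumerate}
\end{theo}

\subsection{Relation to earlier work}
Kupiainen, Rhodes and Vargas \cite{KRV2} continued the correlation functions to a neighborhood of the real weights. Huang \cite{Hu} reached the pencil region, which is $|\Im\theta_j|<\Re\theta_j$ in our notation, and raised the problem of the line $Q+i\R$; his article is our starting point. At fixed $\gamma$, the continuation to $\cT$ follows from the work of Guillarmou, Kupiainen, Rhodes and Vargas \cite{GKRV1,GKRV2} and their work with Baverez \cite{BGKRV}. We use their results and add bounds that are uniform as $\gamma\to0$.

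The semiclassical limit for real weights is due to Lacoin, Rhodes and Vargas \cite{LRV}; see Cercl\'e \cite{Ce} for the boundary theory. These proofs use positivity of the measure. Desiraju, Ghosal and Prokhorov \cite{DGP} treat the one-point conformal block of the torus. Theorem~\ref{th:main} was predicted by Seiberg \cite{Se} and by Hadasz and Jask\'olski. The latter introduced the action \eqref{eq:action}, up to normalization, derived Polyakov's relation for it \cite{HJ1}, and compared it with the DOZZ formula when $n=3$ \cite{HJ2}. We know of no earlier proof of either theorem for $n\geq4$.

That the BPZ equation should produce the classical solution is a standard heuristic \cite{HMW,GT}, and Section~\ref{sec:local} makes it rigorous. The rescaling there is in the spirit of Zalcman's lemma and of viscosity solutions. The facts on saddles in Section~\ref{sec:classical} adapt arguments of Hejhal \cite{He}, Faltings \cite{Fa} and Etingof, Frenkel and Kazhdan \cite{EFK}.

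\subsection{Motivations from the bootstrap, and method}
In the conformal bootstrap, correlation functions on the spectrum line are the spectral coefficients of the amplitude of a sphere with holes. Theorem~\ref{th:main} identifies the spectral parameter with the length of a geodesic.

The same picture drives the proof. Bessel's inequality bounds the oscillatory quantity $Z$ by the norm of the amplitude, which is a positive path integral. We cut the holes along the geodesics $\partial\Sigma$, and the bound then has the correct exponential order. For the lower bound, we show that wherever the upper bound is attained, the BPZ equations force $Z$ to follow one saddle in a whole neighborhood. Jensen's inequality shows that it is attained at $p=0$, and $\cX_\R$ is connected.

\section{Preliminaries}\label{sec:prelim}
\emph{Notations.} We assume $\gamma\leq1$. Constants $C$ do not depend on $\gamma$. We set $\Delta_\alpha=\frac\alpha2(Q-\frac\alpha2)$, so that $4\hbar\Delta_{\alpha_j}=(1+\hbar)^2-\theta_j^2$. We abbreviate plurisubharmonic to psh.

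\subsection{The Liouville field}
For a signed measure $\omega$ let
\[
U_\omega(w)=\int\log|w-w'|\,d\omega(w'),\qquad \cC(\omega)=\frac12\iint_{w\neq w'}\log|w-w'|\,d\omega\,d\omega .
\]
Let $m$ be a probability measure with density $O((1+|w|)^{-4})$, and let $X_m$ be the GFF on the sphere with zero $m$-average. For real weights put $a=\sum\alpha_j-2Q$ and $\omega=\sum\alpha_j\delta_{z_j}-am$, and define
\begin{equation}\label{eq:LF}
\LF^\alpha[F]=2e^{-\cC(\omega)}\int_\R\E\Big[e^{a\int\phi\,dm}F(\phi)\Big]dc,\qquad\phi=X_m+c-U_\omega .
\end{equation}
By Girsanov's theorem this does not depend on $m$. For the same reason $\LF^\alpha$ is obtained from the measure $\LF$ without insertions by inserting $V_{\alpha_j}(z_j)=\lim\epsilon^{\alpha_j^2/2}e^{\alpha_j\phi_\epsilon(z_j)}$, where $\phi_\epsilon$ is the circle average. Let $M_\phi=\lim\epsilon^{\gamma^2/2}e^{\gamma\phi_\epsilon}d^2w$. The correlation function is $\LF^\alpha[e^{-\mu M_\phi(\C)}]$. Taking for $m$ the uniform measure on the unit circle gives the formula used in \cite{KRV2,Hu}.

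The correlation functions are M\"obius covariant \cite{DKRV}. Under the Seiberg bounds, $Y$ satisfies the BPZ equation \cite{KRV1}
\begin{equation}\label{eq:BPZ}
\partial_w^2Y+\sum_j\Big(\frac{\hbar\Delta_{\alpha_j}}{(w-z_j)^2}+\frac{\hbar\partial_{z_j}}{w-z_j}\Big)Y=0
\end{equation}
and its analogue in $\bar w,\bar z_j$. These identities persist under analytic continuation.

\subsection{Cutting along discs}
Let $f_1,\dots,f_n$ be univalent near $\overline\D$, with disjoint images $\overline{D_j}=f_j(\overline\D)\subset\C$. Put $r_j=|f_j'(0)|$ and $\Sigma=\widehat\C\setminus\bigcup D_j$. Let $\phi_j$ be the trace of $\phi\circ f_j+Q\log|f_j'|$ on the unit circle, and let $c_j$ be its mean.

Let $\cH$ be the $L^2$ space of fields on the circle whose mean $c$ has Lebesgue measure and whose centered part is the GFF of the circle. For $\beta\geq0$ let $\cH_\beta=e^{-\beta\min(c,0)}\cH=\cH+e^{-\beta c}\cH$. Define the amplitude of $\Sigma$ and the state of a disc by
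\[
\cA(F)=\LF\Big[e^{Q\sum c_j}F(\phi_1,\dots,\phi_n)e^{-\mu M_\phi(\Sigma)}\Big],\qquad
\Psi_\alpha^\zeta=e^{-Qc}\,\E\big[V_\alpha(\zeta)e^{-\mu M_\phi(\D)}\big].
\]
In the second formula $\phi$ is a Dirichlet GFF in $\D$ plus the harmonic extension of the boundary field. The Markov property and the conformal covariance of $M_\phi$ give, for real parameters,
\begin{align}
\Big\langle\prod_jV_{\alpha_j}(f_j(\zeta_j))\Big\rangle&=\prod_j|f_j'(\zeta_j)|^{-2\Delta_{\alpha_j}}\ \cA\Big(\bigotimes_j\Psi_{\alpha_j}^{\zeta_j}\Big),\label{eq:glue}\\
\cA\big(e^{-\sum\beta_jc_j}F\big)&=\prod_jr_j^{2\Delta_{Q-\beta_j}}\ \LF^{Q-\beta}\big[F(\phi_1,\dots,\phi_n)e^{-\mu M_\phi(\Sigma)}\big].\label{eq:amp}
\end{align}
In \eqref{eq:amp} the insertions are at the points $f_j(0)$.

\subsection{The Hamiltonian}
By Girsanov's theorem,
\begin{equation}\label{eq:Psi}
\Psi_\alpha\coloneqq\Psi_\alpha^0=e^{(\alpha-Q)c}\,\E\Big[\exp\Big(-\mu\int_\D|\zeta|^{-\gamma\alpha}dM_\phi\Big)\Big].
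\end{equation}
We use four results from \cite{GKRV1} and \cite[Theorem 1.2]{BGKRV}.
\begin{itemize}
\item[(H1)] Dilations act by the positivity preserving semigroup of the operator $\mathbf H=-\frac12\partial_c^2+\frac{Q^2}2+\mathbf P+\mu e^{\gamma c}\mathsf V$, which is defined by its closed quadratic form. Here $\mathbf P\geq0$ acts on the centered field, $\mathbf P1=0$, and $\mathsf V\geq0$ is a function of that field with mean $2\pi$. The generator $\Pi$ of rotations commutes with $\mathbf H$ and satisfies $|\Pi|\leq\mathbf P$. For real $\alpha<Q$,
\[
\Psi_\alpha^{e^{-t+i\vartheta}\zeta}=e^{2\Delta_\alpha t}e^{-t\mathbf H+i\vartheta\Pi}\Psi_\alpha^\zeta .
\]
\item[(H2)] The state $\Psi_\alpha$ is entire in $\alpha$, with values in $\cH_\beta$ for $\beta>|\Re\alpha-Q|$, and $\Psi_\alpha=R(\alpha)\Psi_{2Q-\alpha}$. With \eqref{eq:param}, the reflection coefficient is $R=N(-\theta)/N(\theta)$. Thus $N(\theta)\Psi_\alpha$ is even in $\theta$. It is entire, since its only possible singularity in $\Re\theta\geq0$ is a simple pole at $0$.
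\item[(H3)] Let $\chi(c)$ be smooth, equal to $1$ for $c\leq-1$ and to $0$ for $c\geq0$. For small $\sigma=Q-\alpha>0$, the construction in \cite[Section 6]{GKRV1} reads $\Psi_\alpha=\chi e^{-\sigma c}-\mathbf R\,(\mathbf H-2\Delta_\alpha)(\chi e^{-\sigma c})$, where $\mathbf R$ is the resolvent of $\mathbf H$ on $\cH$ at $2\Delta_\alpha$.
\item[(H4)] Dropping the descendants from the Plancherel formula gives Bessel's inequality $\int_0^\infty|\langle F,\Psi_{Q+iP}\rangle|^2dP\leq2\pi\|F\|_\cH^2$.
\end{itemize}

\subsection{Uniform estimates}
The next two lemmas are proved in Appendix~\ref{app:gauss}, and the proposition in Appendix~\ref{app:apriori}.

\begin{lemm}[Negative moments]\label{lem:neg}
Let $\mathsf M=\int e^{\gamma X_m-\frac{\gamma^2}2\E[X_m^2]}dm$. For every $k>0$, the moments $\E[\mathsf M^{-s}]$ are bounded uniformly in $\gamma\leq1$ and $0\leq s\leq k/\hbar$.
\end{lemm}

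\begin{lemm}[Trace estimate]\label{lem:trace}
Let $\operatorname{tr}\phi$ denote the traces of the fields $\phi\circ f_j$ on the unit circle. There are $C,q<\infty$, depending only on the maps $f_j$ and locally uniformly on them, such that for $F\in\cH^{\otimes n}$ and $W=W(c,X_m)\geq0$,
\[
\int_\R\E\big[|F(\operatorname{tr}(X_m+c))|\,W\big]dc\leq C\|F\|\ \Big\|\int_\R W^2dc\Big\|_{L^q(\mathbb P)}^{1/2}.
\]
\end{lemm}

\begin{prop}[A priori bound]\label{prop:apriori}
Fix a compact subset of $\cT$. For $\gamma$ below a threshold depending only on this set, $Z$ and $Y$ are real analytic in distinct points $w,z_1,\dots,z_n$. Near any configuration they extend holomorphically to a complex neighborhood in all variables which does not depend on $\gamma$, and there they are bounded by $e^{C/\hbar}$.
\end{prop}

We take for $\cU$ a union of small balls centered on $\cX$. In each ball we fix a base point $w_0$, and we choose the ball so small that the proposition applies in it.

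\begin{lemm}[Harmonic measure]\label{lem:harm}
Let $v_\gamma\leq C$ be psh in a polydisc with real center. Suppose that $v_\gamma^+\to0$ in measure on the real points. Then $\limsup_{\gamma\to0,\,x'\to x}v_\gamma(x')\leq L|\Im x|$ in a smaller polydisc, where $L$ depends only on $C$ and the radii.
\end{lemm}
\begin{proof}
If no coordinate of $x$ is real, apply the Poisson inequality on a half-disc in each variable. This gives $v_\gamma^+(x)\leq L|\Im x|+C_x\|v_\gamma^+\|_{L^1}$, where the first term accounts for the circular arcs and the norm is taken over the real points. Now average over small balls and use Fatou's lemma.
\end{proof}

\section{Classical study: saddles and their action}\label{sec:classical}

\subsection{Setup and notations}
Let $x\in\cU$ be non-resonant and let $\xi$ be as in \eqref{eq:xi}. Put
\[
T(w)=\sum_j\Big(\frac{1-\theta_j^2}{4(w-z_j)^2}+\frac{b_j}{w-z_j}\Big),
\]
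and define $\tilde T(\tilde w)$ in the same way with $\tilde z_j,\tilde b_j$. For $\mathbf v\in\C^2\otimes\C^2$, let $\psi(w,\tilde w)$ solve
\begin{equation}\label{eq:oper}
\partial_w^2\psi+T\psi=0,\qquad\partial_{\tilde w}^2\psi+\tilde T\psi=0,\qquad\big(\partial_w^k\partial_{\tilde w}^l\psi(w_0,\bar w_0)\big)_{k,l\in\{0,1\}}=\mathbf v .
\end{equation}
We continue $\psi$ along $\tilde w=\bar w$, following disjoint paths from $w_0$ towards the points $z_j$.

Near $z_j$ set $t=w-z_j$, $\tilde t=\tilde w-\tilde z_j$ and $h=(t\tilde t)^{-1/2}\psi$. Let $\mathbf h=((2t\partial_t)^k(2\tilde t\partial_{\tilde t})^lh)_{k,l\in\{0,1\}}$. The method of Frobenius gives
\begin{equation}\label{eq:frob}
\mathbf h=\big(\Phi(t)t^A\otimes\tilde\Phi(\tilde t)\tilde t^A\big)E_j,\qquad A=\frac12\begin{pmatrix}0&1\\\theta_j^2&0\end{pmatrix}.
\end{equation}
Here $\Phi,\tilde\Phi$ are holomorphic, have determinant $1$ and equal the identity at $0$. The constant $E_j=(E_j^{kl})$ is linear in $\mathbf v$. Consider the following linear equations for $(g,\mathbf v)\in\C^5$:
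\begin{align}
&\sum_j\Big(b_jz_j^k+\tfrac k4(1-\theta_j^2)z_j^{k-1}\Big)(g,\mathbf v)=0\quad(k=0,1,2),\quad\text{and the same with }\tilde b,\tilde z;\tag{W}\\
&E_j^{10}=E_j^{01},\qquad E_j^{11}=\theta_j^2E_j^{00}\qquad(1\leq j\leq n);\tag{M}\\
&\pm\theta_jE_j^{00}-E_j^{10}=e^{\pm\tau_j}g\qquad(1\leq j\leq n,\ \text{both signs}).\tag{F}
\end{align}
For $(g,\mathbf v)\neq0$, (W) says that $T$ and $\tilde T$ vanish to order $4$ at infinity. Equation (M) says that $(A\otimes1)E_j=(1\otimes A)E_j$. Since $e^{2\pi iA}=\cos\pi\theta_j+2i\theta_j^{-1}\sin(\pi\theta_j)A$, this means that $\psi$ is single-valued. Equation (F) fixes the coefficients in \eqref{eq:liouville}. We write the whole system as $\cM(x,\xi)(g,\mathbf v)=0$. The matrix $\cM$ has five columns, and it is holomorphic in $x$ and entire in $\xi$.

\begin{defi}[Saddles]\label{def:saddle}
A \emph{saddle} over $x$ is a pair $(\xi,\mathbf v)$ with $\cM(x,\xi)(1,\mathbf v)=0$. It is \emph{simple} if the linearization of this equation in $(\xi,\mathbf v)$ is injective.
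\end{defi}

The quantity $\psi\,\partial_w\partial_{\tilde w}\psi-\partial_w\psi\,\partial_{\tilde w}\psi$ is constant, and equals both $\det\mathbf v$ and $\frac14\det E_j$. So (M) and (F) give
\begin{equation}\label{eq:det}
\det\mathbf v=-\tfrac14(\theta_jE_j^{00}-E_j^{10})(-\theta_jE_j^{00}-E_j^{10})=-\tfrac14g^2 .
\end{equation}
For $g=1$ this is the equation in \eqref{eq:liouville}.

\begin{lemm}[General saddles]\label{lem:saddles}\leavevmode
\begin{enumerate}
\item If $T=O(w^{-4})$, every nonzero single-valued solution of \eqref{eq:oper} has $\det\mathbf v\neq0$, and these solutions span a space of dimension at most $1$. Hence $\ker\cM(x,\xi)$ is zero or is spanned by a vector $(1,\mathbf v)$.
\item A simple saddle over $x_0$ belongs to a holomorphic family $(\xi(x),\mathbf v(x))$ of simple saddles, and there are no other saddles nearby.
\item For almost every $x\in\cU$, all saddles over $x$ are simple.
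\end{enumerate}
\end{lemm}
\begin{proof}
(1) The monodromy of $\partial^2+T$ is irreducible. Otherwise some solution $u_1$ would have a rational logarithmic derivative. Its residues would be $(1\pm\theta_j)/2$ at $z_j$ and $1$ at the zeros of $u_1$, and their sum would be at most $1$ because $u_1=O(w)$. This contradicts $\theta\in\cT$.

A nonzero single-valued $\psi$ with $\det\mathbf v=0$ is a product $u_1(w)\tilde u_1(\tilde w)$, which irreducibility excludes. A complex quadratic form has a nontrivial zero on every space of dimension at least $2$, so the dimension is at most $1$. Finally, $g=0$ forces $\mathbf v=0$ by \eqref{eq:det}.

(2) We show that the set $\mathcal L$ of all triples $(x,\xi,\mathbf v)$ that are saddles has dimension at least $d$ at each point. Consider irreducible $n$-tuples of non-scalar matrices of $SL_2(\C)$ with traces $-2\cos\pi\theta_j$ and product $1$. The product map is a submersion at irreducible tuples, so they form a holomorphic family of manifolds of dimension $2n-3$.

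Assume the six equations (W). Then (M) says that two points of this manifold coincide: the monodromy of $T$, and the dual monodromy of $\tilde T$ conjugated by $\mathbf v$. This is $2n-3$ equations. By \eqref{eq:det}, (F) then reduces to $\det\mathbf v=-\frac14$ and its $n$ equations with the sign $+$. In total there are $3n+4$ equations, which is the number of unknowns $(\xi,\mathbf v)$. So $\dim\mathcal L\geq d$.

Near a simple saddle, the implicit function theorem places $\mathcal L$ inside a holomorphic graph over $x$. By dimension, $\mathcal L$ equals that graph.

(3) Assume that no $\theta_j$ is an integer. Consider a solution of the equations of $\mathcal L$, linearized in all variables, with
\[
\dot\theta=\dot{\tilde z}=\dot{\tilde b}=0,\qquad\dot z_1=\dot z_2=\dot z_3=0 .
\]
Given (W), these are $d$ linear conditions. We show that the solution vanishes.

Write $\psi=u_1\tilde u_1+u_2\tilde u_2$ with $\tilde u_1,\tilde u_2$ fixed. By (M), the pairs $(\dot u_1,\dot u_2)$ and $(u_1,u_2)$ have the same monodromy. So
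\[
\Xi=\frac{\dot u_1u_2-\dot u_2u_1}{u_1'u_2-u_2'u_1}
\]
is single-valued and independent of the basis. In the Frobenius basis at $z_j$, the function $\dot u_i+\dot z_ju_i'$ is $u_i$ times a holomorphic function, and $u_1u_2=O(w-z_j)$. Hence $\Xi$ is regular at $z_j$, with value $-\dot z_j$. Also $\Xi=O(w^2)$ by (W). So $\Xi$ is a quadratic polynomial with three zeros, and $\Xi=0$.

It follows that $\dot z=0$ and $\dot u_i=\lambda(w)u_i$. The Wronskian is fixed by \eqref{eq:det}, so $\lambda=0$. Then $\dot{\mathbf v}=0$ and $\dot b=0$, and $\dot\tau=0$ by (F).

Thus the linearized equations have a solution space of dimension at most $d$. Therefore $\mathcal L$ is a manifold of dimension $d$ with this tangent space. The saddles that are not simple are the critical points of the projection to $x$, and Sard's theorem applies.
\end{proof}

\subsection{Saddles on the spectrum line}
\begin{lemm}[Reality]\label{lem:real}
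If $x\in\cX_\R$, every saddle over $x$ is simple, has $\xi\in\R^d$, and has $\psi(w,\bar w)$ real.
\end{lemm}
\begin{proof}
The function $q(w)=T(w)-\overline{\tilde T(\bar w)}$ has simple poles and is $O(w^{-4})$. By \eqref{eq:oper},
\begin{equation}\label{eq:ibp}
\partial\big(\bar q\,(\bar\psi\,\partial\psi-\psi\,\partial\bar\psi)\big)=-|q|^2|\psi|^2 .
\end{equation}
Near $z_j$ we have $\psi=O(|t|^{1-\epsilon})$ and $\nabla\psi=O(|t|^{-\epsilon})$. At infinity $|w|^{-2}\psi$ is smooth in $1/w$, so $\bar\psi\partial\psi-\psi\partial\bar\psi=O(|w|^2)$. Hence all boundary terms vanish when \eqref{eq:ibp} is integrated. So $q=0$, that is, $\tilde b=\bar b$.

Now $\bar\psi$ solves the same equations as $\psi$. By Lemma~\ref{lem:saddles}(1), $\psi=\lambda\psi_0$ with $\psi_0$ real. For $\psi_0$ the two factors in \eqref{eq:det} are complex conjugate, since $\theta_j\in i\R$. Thus $\lambda^2>0$, the function $\psi$ is real, and $e^{-\tau_j}=\overline{e^{\tau_j}}$. So $\tau_j\in i\R$, and $\xi$ is real by \eqref{eq:xi}.

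Let $(\dot\xi,\dot\psi)$ solve the linearized equations. Then $\dot\psi$ is single-valued and $\partial^2\dot\psi+T\dot\psi=-\dot T\psi$, where $\dot T$ has simple poles and is $O(w^{-4})$. Therefore
\[
\partial\big(\overline{\dot T}\,(\psi\,\partial\dot\psi-\dot\psi\,\partial\psi)\big)=-|\dot T|^2\psi^2 .
\]
Integrating as before gives $\dot b=0$, and likewise $\dot{\tilde b}=0$. Then $\dot\psi=\lambda\psi$ for a constant $\lambda$. Equation (F) gives $\pm\dot\tau_j=\lambda$ for both signs, so $\lambda=\dot\tau_j=0$.
\end{proof}

Let $D_j$ be the $j$-th cylinder of the grafted metric together with $z_j$, and let $r_j$ be its conformal radius at $z_j$. Take the coordinate $\zeta=t+O(t^2)$ in which $D_j=\{|\zeta|<r_j\}$. The metric is $p_j^2|d\zeta/\zeta|^2$ on $D_j$. On the adjacent collar of $\Sigma$,
\begin{equation}\label{eq:collar}
\psi=e^{-\varphi/2}=\Big|\frac\zeta{\zeta'}\Big|\,\frac{\sin\big(p_j(\lambda_j-\log|\zeta|)\big)}{p_j},\qquad\lambda_j=\log r_j+\frac\pi{2|p_j|}.
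\end{equation}
This formula continues $\psi$ to $D_j\setminus\{z_j\}$. At a cusp, the first formula holds with $p_j=0$, for a suitable local coordinate $\zeta$ and some $\lambda_j\in\R$. Since the curvature of $\Sigma$ is constant, $-\partial^2\psi/\psi$ is holomorphic. From \eqref{eq:collar} we read off $E_j^{00}=\sin(p_j\lambda_j)/p_j$ and $E_j^{10}=-\cos(p_j\lambda_j)$. So $\psi$ is a saddle with $\tau_j=ip_j\lambda_j$.

We call it the \emph{geometric saddle} and denote its covector by $\xi^0(x)$. For $p\in\R^n$ we use the lengths $2\pi|p_j|$.

When all $p_j>0$, put
\[
\nu=\frac1{2\pi}e^\varphi\mathbf 1_\Sigma\,d^2w,\qquad\omega_0=\sum_j\delta_{z_j}-\nu,\qquad J=\cC(\omega_0)-\frac12\int\varphi\,d\nu .
\]
By Gauss--Bonnet, $\nu$ has mass $n-2$. The function $\varphi$ is $C^1$ across $\partial\Sigma$, so comparing Laplacians gives
\begin{equation}\label{eq:pot}
\tfrac12\varphi=\kappa-U_{\omega_0}.
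\end{equation}
Consequently $\cC(\omega_0)=\kappa-\frac12\sum\log p_j+\frac14\int\varphi\,d\nu$. By Green's formula, the finite part of $\frac1{16\pi}\int|\nabla\varphi|^2$ is $-\cC(\omega_0)$. So \eqref{eq:action} becomes
\begin{equation}\label{eq:action2}
S=J+\frac{n-2}2+\sum_j\Big(\frac{p_j^2}2\log r_j+\frac\pi2p_j\Big).
\end{equation}

\begin{prop}[Polyakov's relation]\label{prop:polyakov}
The geometric saddle is real analytic on $\cX_\R$. The action $S$ extends to a real analytic function on $\cX_\R$, even in each $p_j$, with $dS=-\xi^0\cdot dx$.
\end{prop}
\begin{proof}
By Lemmas~\ref{lem:real} and~\ref{lem:saddles}(2), the geometric saddle over $x_0\in\cX_\R$ belongs to a holomorphic family, which is real for real $x$. We check that it stays geometric.

Let $u_\pm=t^{(1\pm\theta_j)/2}(1+O(t))$ be the Frobenius solutions, and put $\zeta=(u_+/u_-)^{1/\theta_j}$. This is holomorphic in $x$, also at $\theta_j=0$, where the two power series coincide. For $x$ near $x_0$ it is univalent on a fixed neighborhood of $\overline{D_j}$, or of $z_j$ if $x_0$ has a cusp there. Equation (F) gives $\sinh\tau_j=\theta_jE_j^{00}$, so $\lambda_j=\tau_j/\theta_j$ is holomorphic too. In this coordinate $\psi$ is given by the first formula in \eqref{eq:collar}.

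Hence, for real $x$ near $x_0$, we have $\psi>0$ outside the disjoint discs $\{\log|\zeta|<\lambda_j-\pi/(2|p_j|)\}$. Their boundaries are geodesics of length $2\pi|p_j|$ for the hyperbolic metric $\psi^{-2}|dw|^2$, and $\arg\zeta$ parametrizes them at constant speed. By the uniqueness in Mondello's theorem, the saddle is geometric.

Next we differentiate \eqref{eq:action2} where all $p_j>0$. By continuity we may assume $\infty\notin\partial\Sigma$. We regard
\[
S=\cC(\omega_0)-\frac12\int(\varphi-1)\,d\nu+\sum_j\Big(\frac{p_j^2}2\log r_j+\frac\pi2p_j\Big)
\]
as a function of the density of $\nu$, the discs $D_j$, the points $z_j$ and the numbers $p_j$.

By \eqref{eq:pot}, a variation $\dot\nu$ changes $\cC(\omega_0)$ by $\int(\frac12\varphi-\kappa)d\dot\nu$. The term with $\kappa$ vanishes because the mass is fixed. The interior part of $\frac12\int\varphi\,d\dot\nu$ cancels against the variation of the second term. If $\partial D_j$ moves outwards with normal speed $\mathsf s$, what remains is $-\frac1{4\pi}\int_{\partial D_j}e^\varphi\mathsf s\,|dw|$. Hadamard's formula gives
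\[
\frac{p_j^2}2\,\frac{\dot r_j}{r_j}=\frac{p_j^2}{4\pi}\int_{\partial D_j}\Big|\frac{\zeta'}\zeta\Big|^2\mathsf s\,|dw|,
\]
which cancels it. So only the explicit dependence on $p$ and $z$ contributes.

First, $\partial_{p_j}S=p_j\log r_j+\frac\pi2=p_j\lambda_j=-i\tau_j$. Second, write $\zeta=t+\eta t^2+\cdots$. In $D_j$ we have $U_{\omega_0}=\log|\zeta/\zeta'|+\mathrm{const}$, so $\partial_{z_j}\cC(\omega_0)=-\eta/2$. Also $\partial_{z_j}\log r_j=-\eta$. On the other hand $T=\frac{1+p_j^2}4(\zeta'/\zeta)^2+\frac12\{\zeta,w\}$, where the braces denote the Schwarzian derivative. So $b_j=(1+p_j^2)\eta/2=-\partial_{z_j}S$.

This proves $dS=-\xi^0\cdot dx$ for positive $p$. The form $\xi^0\cdot dx$ is real analytic, hence closed on $\cX_\R$, and it is invariant under $p_j\mapsto-p_j$. Integrating it in $p$ extends $S$.
\end{proof}

\section{Local study: blow-up method}\label{sec:local}
Let $\mathbf Y=(\partial_w^k\partial_{\tilde w}^lY(w_0,\bar w_0))_{k,l\in\{0,1\}}$ and $\mathbf F=(Z,\mathbf Y)$. We first show that, at scale $\hbar$, the vector $\mathbf F$ solves the constant coefficient system with symbol $\cM$.

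\subsection{The limiting equations}
\begin{prop}\label{prop:blowup}
The following hold near any non-resonant point of $\cU$.
\begin{enumerate}
\item $|\mathbf F(x)|\leq C\hbar^{-1}\sup_{|x'-x|\leq C\hbar}|Z(x')|$.
\item Let $\gamma\to0$ and $x_\gamma\to x$. Suppose that constant multiples of $y\mapsto\mathbf F(x_\gamma+\hbar y)$ converge locally uniformly on $\C^d$ to a function $\mathbf f$ of exponential type. Then $\cM(x,\partial_y)\mathbf f=0$.
\end{enumerate}
\end{prop}
\begin{proof}
\emph{Local operators.} Consider first order operators $B=B_0+\sum_i(B_i\hbar\partial_{z_i}+\tilde B_i\hbar\partial_{\tilde z_i})$, with bounded matrix coefficients that are holomorphic in $x$ and continuous in $\hbar\geq0$. For a product of $l$ of them, Cauchy's estimates on $l$ nested balls give
\begin{equation}\label{eq:cauchy}
|B^{(1)}\cdots B^{(l)}f(x)|\leq C^l(1+l/R)^l\sup_{|x'-x|\leq R\hbar}|f(x')| .
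\end{equation}
Call a series of such products \emph{local} if, for some fixed $R$, these bounds are summable uniformly in $\hbar$. Its \emph{symbol} is obtained by replacing $\hbar\partial_{z_i},\hbar\partial_{\tilde z_i}$ by $b_i,\tilde b_i$ and then setting $\hbar=0$. Compositions of local operators are local. Under the rescaling in (2), a local operator converges to the constant coefficient operator given by its symbol at $x$. This is clear for each term, and \eqref{eq:cauchy} gives dominated convergence.

\emph{Transport.} Along a path in $w$ avoiding the $z_j$, the BPZ equations give a system $\frac d{ds}\mathbf Y=B(s)\mathbf Y$ with $B(s)$ of first order. We let the final part of the $j$-th path move rigidly with $z_j$, which only adds $O(\hbar)$ to the coefficients. The $l$-th term of the Picard series carries a factor $C^l/l!$. For $R$ large, \eqref{eq:cauchy} shows that transport is a local operator. Its symbol is the transport for \eqref{eq:oper}.

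\emph{Frobenius series.} Near $z_j$ put $h=(t\tilde t)^{-(1+\hbar)/2}Y$ and define $\mathbf h$ as before. At fixed $t$, the operator $\partial_{z_j}$ in \eqref{eq:BPZ} becomes $\partial_{z_j}-\partial_t$. The equation then reads
\[
t\partial_t\mathbf h=\Big(A+\sum_{k\geq1}t^kB_k\Big)\mathbf h ,
\]
where the $B_k$ are first order operators in $z$ with coefficients $O(C^k)$. They act on the first tensor factor, and they contain no derivative in $\theta$. Define $\Phi=\sum t^k\Phi_k$ by
\[
\Phi_0=1,\qquad(k-\operatorname{ad}A)\Phi_k=\sum_{i<k}B_{k-i}\Phi_i .
\]
The eigenvalues of $\operatorname{ad}A$ are $0$ and $\pm\theta_j$, so non-resonance gives $\|(k-\operatorname{ad}A)^{-1}\|\leq C/k$. Hence $\Phi_k$ is a sum of at most $2^k$ terms. Each has $l\leq k$ factors $B$, with total weight at most $C^k/l!$. By \eqref{eq:cauchy}, $\Phi(t)$ is local for $|t|\leq r_0$, where $r_0$ is independent of $\hbar$. The inverse series solves the same recursion with right side $-\sum_{i<k}(\Phi^{-1})_iB_{k-i}$, so it is local too. The operator $\tilde\Phi$ is defined in the same way and commutes with $\Phi$.

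Transport $\mathbf Y$ to $t=\tilde t=r_0$, and define $\hat E_j(x)$ by imposing \eqref{eq:frob} there. The map $\mathbf Y\mapsto\hat E_j$ is local, has a local inverse, and has symbol $\mathbf v\mapsto E_j$. For real positions, $Y$ is real analytic, and its derivatives in $w,\bar w$ are determined by its Cauchy data. So the transported solution is $Y$ itself, and \eqref{eq:frob} holds with $\hat E_j$ on the universal cover of $0<|t|\leq r_0$. Since $Y$ is single-valued, $\hat E_j$ satisfies (M).

\emph{Fusion.} Take $\theta\in(0,\frac14)^n$ and real positions. By \eqref{eq:frob} and (M),
\[
\lim_{t\to0}|t|^{\theta_j}h=\frac{\theta_j\hat E_j^{00}-\hat E_j^{10}}{2\theta_j}.
\]
The left side is the limit of $|t|^{-\gamma\alpha_j/2}Y$. By dominated convergence in \eqref{eq:LF}, the two insertions merge into $V_{\alpha_j-\gamma/2}(z_j)$. So the limit is $\frac{N(\theta_j)}{N(\theta_j+\hbar)}Z(\theta+\hbar e_j,z)$, where $e_j$ is the $j$-th basis vector. This proves the case $+$ of
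\begin{equation}\label{eq:fusion}
\pm\theta_j\hat E_j^{00}-\hat E_j^{10}=\frac{\Gamma(1\pm\theta_j)}{\Gamma(1+\hbar\pm\theta_j)}\,Z(\theta\pm\hbar e_j,z).
\end{equation}
The non-resonant part of $\cT$ is connected. By Proposition~\ref{prop:apriori}, for small $\gamma$ the identity continues along a compact path of weights to the point under study. The vector $\hat E_j$ is even in $\theta_j$, because $Y$ is even and all the operators depend only on $\theta_j^2$. This gives the case $-$.

\emph{Conclusion.} By (M) and \eqref{eq:fusion}, $|\theta_1\hat E_1|\leq C\max_\pm|Z(\theta\pm\hbar e_1)|$. The maximum principle on a disc of radius $2\hbar$ in $\theta_1$ removes the factor $\theta_1$ at the cost of $C/\hbar$. Applying the local inverse proves (1).

In the limit (2), the shift by $\pm\hbar e_j$ has symbol $e^{\pm\tau_j}$, and the ratio of Gamma functions tends to $1$. So we obtain (M) and (F). Finally, M\"obius covariance says that $\sum_j\hbar(z_j^k\partial_{z_j}+k\Delta_{\alpha_j}z_j^{k-1})$ annihilates $Z$ and sends $Y$ to $-\hbar(w^k\partial_w+k\Delta_{-\gamma/2}w^{k-1})Y$. By \eqref{eq:BPZ}, the Cauchy data of the last expression are $\hbar$ times a local operator applied to $\mathbf Y$. The same holds in the conjugate variables. This gives (W).
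\end{proof}

\subsection{Convergence near a contact point}
In this subsection $\gamma\to0$ either through all values or along a fixed sequence. Put
\[
u_\gamma=\hbar\log|Z|,\qquad u^*(x)=\limsup_{\gamma\to0,\ x'\to x}u_\gamma(x').
\]
For a compact convex set $K=-K\subset\C^d$, let $s_K(y)=\max_{\eta\in K}\Re(\eta\cdot y)$.

\begin{theo}[Local version of the main theorems]\label{th:local}
Let $x_0\in\cU$ be non-resonant, $a_0\in\R$ and $\xi_0\in\C^d$. Assume that
\begin{itemize}
\item[(i)] $u^*(x_0+y)\leq a_0+\Re(\xi_0\cdot y)+s_K(y)+o(|y|)$;
\item[(ii)] $\liminf_{\gamma\to0}\sup_Bu_\gamma\geq a_0$ for every ball $B$ centered at $x_0$.
\end{itemize}
Then some saddle over $x_0$ has $\xi\in\xi_0+K$.

Suppose in addition that the only such saddle has $\xi=\xi_0$ and is simple. Let $(\xi(x),\mathbf v(x))$ be its holomorphic family. Then $u_\gamma(x_0)\to a_0$. Moreover, on a fixed neighborhood of $x_0$ the function $Z$ eventually has no zeros, and uniformly there
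\[
\hbar\nabla Z/Z\longrightarrow\xi(x),\qquad\mathbf Y/Z\longrightarrow\mathbf v(x).
\]
\end{theo}
\begin{proof}
\emph{Choice of the center.} Fix $\epsilon>0$ and consider the norm $\mathsf n(y)=s_K(y)+\epsilon|y|$. Take $\rho\leq\epsilon$ so small that the error term in (i) is at most $\epsilon|y|/2$ for $|y|\leq\rho$. Take any sequence $\gamma\to0$ and any points $x'_\gamma$ with $|x'_\gamma-x_0|\leq\rho'$, where $\rho'$ is chosen below. Let $x_\gamma$ maximize
\[
\Theta(x)=\hbar\log|\mathbf F(x)|-a_0-\Re\big(\xi_0\cdot(x-x_0)\big)-\mathsf n(x-x'_\gamma)
\]
over $|x-x_0|\leq\rho$.

By Proposition~\ref{prop:blowup}(1), assumption (i) also holds for $\hbar\log|\mathbf F|$. So $\Theta\leq-\epsilon\rho/4+C\rho'+o(1)$ on $\rho/2\leq|x-x_0|\leq\rho$. By (ii), the maximum is at least $-C\rho'-o(1)$. We fix $\rho'$ with $2C\rho'<\epsilon\rho/4$. Then $|x_\gamma-x_0|<\rho/2$ for small $\gamma$.

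\emph{Blow-up.} Put $\mathbf f_\gamma(y)=\mathbf F(x_\gamma+\hbar y)/|\mathbf F(x_\gamma)|$. Maximality and the triangle inequality give
\[
|\mathbf f_\gamma(0)|=1,\qquad|\mathbf f_\gamma(y)|\leq e^{\Re(\xi_0\cdot y)+\mathsf n(y)}\quad\text{for }|y|\leq\rho/(2\hbar).
\]
Along a subsequence, $x_\gamma\to x_*$ and $\mathbf f_\gamma\to\mathbf f$, where $\mathbf f$ is entire and obeys the same bounds. By Proposition~\ref{prop:blowup}(2), $\cM(x_*,\partial_y)\mathbf f=0$.

Let $O$ be the open convex set $\xi_0+K+\{|\eta|<2\epsilon\}$. By the P\'olya--Ehrenpreis--Martineau theorem \cite[Theorem 4.5.3]{Ho}, $\mathbf f(y)=\langle\Lambda,e^{\xi\cdot y}\rangle$ for a $\C^5$-valued continuous functional $\Lambda$ on the holomorphic functions of $\xi\in O$. Exponentials span a dense subspace, so $\cM(x_*,\cdot)\Lambda=0$. By Cramer's rule, $\Lambda$ is annihilated by the ideal $\mathcal I$ generated by the $5\times5$ minors of $\cM(x_*,\cdot)$.

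If these minors had no common zero in $O$, Cartan's theorem B would give $1\in\mathcal I$, and so $\mathbf f=0$. Thus $\cM(x_*,\xi)$ has a kernel for some $\xi\in O$. Letting $\epsilon\to0$ and using Lemma~\ref{lem:saddles}(1) proves the first claim.

\emph{The simple case.} Use compactness of $K$ and Lemma~\ref{lem:saddles} to choose $\epsilon$, and then $\rho$, as follows. For $|x-x_0|\leq\rho$, the only saddle over $x$ with $\xi\in O$ is $(\xi(x),\mathbf v(x))$, it is simple, and $|\xi(x)-\xi_0|\leq\epsilon/2$.

Near $\xi(x_*)$, row and column operations reduce $\cM(x_*,\cdot)$ to the direct sum of the $4\times4$ identity and one column. This column vanishes at $\xi(x_*)$, and its differential there is injective because the saddle is simple. So the minors generate the maximal ideal at that point. By theorem B, each coordinate of $\xi-\xi(x_*)$ lies in $\mathcal I$. Hence
\begin{equation}\label{eq:pure}
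\mathbf f(y)=\lambda\,e^{\xi(x_*)\cdot y}\,(1,\mathbf v(x_*)),\qquad\lambda\neq0 .
\end{equation}

Suppose that $x_\gamma\neq x'_\gamma$, and let $e$ be the unit vector in the direction of $x_\gamma-x'_\gamma$. Then $\Theta$ is differentiable along $e$ at its interior maximum $x_\gamma$. So the derivative of $\log|\mathbf f_\gamma(y)|-\Re(\xi_0\cdot y)$ at $0$ along $e$ equals $\mathsf n(e)\geq\epsilon$. By \eqref{eq:pure}, this derivative is at most $\epsilon/2+o(1)$. Therefore $x_\gamma=x'_\gamma$ for small $\gamma$ in the subsequence.

The sequence and the points $x'_\gamma$ were arbitrary. So \eqref{eq:pure} gives the absence of zeros and the uniform convergence on $|x-x_0|\leq\rho'$. In particular the $u_\gamma$ are equicontinuous there, and (i) and (ii) give $u_\gamma(x_0)\to a_0$.
\end{proof}

Applying the transport operator to \eqref{eq:pure} shows also that $Y/Z\to\psi_x$, locally uniformly in $w$ away from the insertions.

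\section{Global study: estimates on the spectrum line}\label{sec:global}
Let all $p_j>0$, and assume that $\infty$ is an interior point of the hyperbolic part $\Sigma$. We cut along the geodesics $\partial\Sigma$, using conformal maps $f_j:\D\to D_j$ with $f_j(0)=z_j$.

Take $\beta=0$ in \eqref{eq:amp} and $m=\nu/(n-2)$ in \eqref{eq:LF}. Then $\omega=Q\omega_0$. Using \eqref{eq:pot} and shifting $c$, we get $\phi=X_m+c+\frac Q2\varphi$ and
\begin{equation}\label{eq:sharp}
\cA(F)=2e^{-Q^2J}\prod_jr_j^{Q^2/2}\int_\R\E\big[F(\phi_1,\dots,\phi_n)\,W\big]dc,\qquad W=e^{(n-2)Qc-\mu M_\phi(\Sigma)} .
\end{equation}
The metric on $D_j$ is a flat cylinder, so
\begin{equation}\label{eq:const}
\phi_j=(X_m+c)\circ f_j+Q\log p_j\qquad\text{on the unit circle}.
\end{equation}
This is the reason for cutting along geodesics. The classical part of $\phi_j$ is a constant, and translation by a constant is an isometry of $\cH$.

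We have $\frac{\gamma Q}2=1+\hbar$. On $\Sigma$ we have $\varphi=-4\log(1+|w|)+O(1)$, while the regular part of the variance of $X_m$ is $2\log(1+|w|)+O(1)$. With $\mathsf M$ as in Lemma~\ref{lem:neg}, it follows that
\begin{equation}\label{eq:mass}
\mu M_\phi(\Sigma)=\frac{n-2}{2\hbar}\,e^{\gamma c+O(\hbar)}\,\mathsf M,
\end{equation}
with a deterministic bound on the error.

\begin{prop}[Upper bound]\label{prop:upper}
Near each point of $\cX_\R$ there is $L$ such that $u^*\leq-\Re S+L|\Im x|$.
\end{prop}
\begin{proof}
The functions $v_\gamma=u_\gamma+\Re S$ are psh, and they are bounded above by Proposition~\ref{prop:apriori}. By Lemma~\ref{lem:harm}, evenness and Fubini's theorem, it suffices to show that $v_\gamma^+\to0$ locally in measure in $p\in(0,\infty)^n$ for each fixed $z$.

Fix $p$. By (W) and Proposition~\ref{prop:polyakov}, a M\"obius map changes $v_\gamma$ by $O(\hbar)$. So we may assume that $\infty$ is interior to $\Sigma$.

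Put $s=2(n-2)Q/\gamma=(n-2)(1+\hbar)/\hbar$. By \eqref{eq:mass} and Stirling's formula,
\[
\int_\R W^2dc\leq\frac{C\,\Gamma(s)}{\gamma\,(s\mathsf M)^s}\leq\gamma^{-C}e^{-(n-2)/\hbar}\,\mathsf M^{-s}.
\]
Combine this with \eqref{eq:sharp}, \eqref{eq:const} and Lemmas~\ref{lem:neg} and~\ref{lem:trace}. Since $Q^2=1/\hbar+O(1)$, the norm of $\cA$ on $\cH^{\otimes n}$ satisfies
\[
\|\cA\|^2\leq\gamma^{-C}e^{-(2J+n-2)/\hbar}\prod_jr_j^{Q^2}.
\]

Now apply (H4) in each variable. This is legitimate because $\cA$ is also bounded on $\cH_1^{\otimes n}$, by Appendix~\ref{app:apriori}. We keep the discs of $p$ fixed and let the momenta $p'$ vary. By the analytic continuation of \eqref{eq:glue},
\[
\int_{\R_+^n}|Z(ip',z)|^2\prod_j\frac{r_j^{p_j'^2/\hbar}}{|N(ip'_j)|^2}\,dp'\leq\gamma^{-C}e^{-(2J+n-2)/\hbar}.
\]
We have $\hbar\log|N(ip'_j)|\to-\pi p'_j/2$ locally uniformly for $p'_j>0$. Compare with \eqref{eq:action2}. For every $\epsilon>0$, the point $p$ has a neighborhood on which $\int e^{2v_\gamma/\hbar}dp'\leq e^{\epsilon/\hbar}$ for small $\gamma$. In that neighborhood the set $\{v_\gamma>\epsilon\}$ has measure at most $e^{-\epsilon/\hbar}$. A finite covering finishes the proof.
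\end{proof}

\begin{prop}[Lower bound at the cusps]\label{prop:lower}
Condition \textup{(ii)} of Theorem~\ref{th:local} holds at $x_0=(0,z)$, with $a_0=-S(0,z)$.
\end{prop}
\begin{proof}
Take the discs of the grafted metric with $p_1=\dots=p_n=\delta$. They shrink to the points $z_j$ as $\delta\to0$, so $\infty$ is interior to $\Sigma$. We use \eqref{eq:glue} and \eqref{eq:sharp} at the real weights $\theta_1=\dots=\theta_n=\delta$, where the integrand is positive.

Restrict the integral to $c\in[0,\gamma]$, insert \eqref{eq:Psi}, and apply Jensen's inequality to all expectations. As $\gamma\to0$, the means in the exponent behave as follows:
\[
\hbar\,\E[\mu M_\phi(\Sigma)]\to\frac{n-2}2,\qquad\hbar\,\E[(\alpha_j-Q)c_j]\to-\delta\log\delta,\qquad\hbar\,\E\Big[\mu\int_\D|\zeta|^{-\gamma\alpha_j}dM\Big]\to\frac\delta4 .
\]
The first two follow from \eqref{eq:mass} and \eqref{eq:const}. For the third, the field in $\D$ has the law of $(X_m+c)\circ f_j+Q\log\delta$, so the mean mass tends to $\delta^2\int_\D|\zeta|^{2\delta-2}d^2\zeta=\pi\delta$. Also $\hbar\log N(\delta)\to\delta\log(2\delta/e)$. Therefore
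\[
\liminf_{\gamma\to0}\hbar\log Z(\delta,\dots,\delta,z)\geq-J-\frac{n-2}2+\frac{\delta^2}2\sum_j\log r_j-C\delta .
\]
By \eqref{eq:collar} and the continuity of $\lambda_j$, we have $\delta\log r_j=O(1)$. By \eqref{eq:action2}, the right side is then $-S(\delta,\dots,\delta,z)+O(\delta)$. It remains to let $\delta\to0$.
\end{proof}

\section{Proof of the main theorems}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
Let $\mathcal G$ be the set of $x_0\in\cX_\R$ at which condition (ii) of Theorem~\ref{th:local} holds with $a_0=-S(x_0)$. It is closed because $S$ is continuous, and it is not empty by Proposition~\ref{prop:lower}.

Let $x_0\in\mathcal G$. By Propositions~\ref{prop:upper} and~\ref{prop:polyakov}, condition (i) holds with
\[
\xi_0=\xi^0(x_0),\qquad K=\{i\eta:\ \eta\in\R^d,\ |\eta|\leq L\}.
\]
By Lemma~\ref{lem:real}, all saddles over $x_0$ are real and simple. So the geometric saddle is the only one with $\xi\in\xi_0+K$. Theorem~\ref{th:local} now gives the absence of zeros and the three convergences on a complex ball around $x_0$. In particular $\mathcal G$ is open.

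Since $\cX_\R$ is connected, $\mathcal G=\cX_\R$. We take for $\mathcal V$ the union of these balls.

Finally, $Z$ is real on $\cX_\R$, since there $\overline{Z(\theta)}=Z(\bar\theta)=Z(-\theta)=Z(\theta)$. It is positive for small positive real $\theta$. Such a point can be joined to any point of $\cX_\R$ by a compact path in $\mathcal V$ which passes through $\theta=0$ and on which $Z$ is real. For small $\gamma$ there are no zeros on this path, so $Z>0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:complex}]
The psh functions $u_\gamma$ are locally bounded above on the connected set $\cU$. By Theorem~\ref{th:main} they do not tend to $-\infty$. So a subsequence converges in $L^1_{loc}$ to a psh function $u$. The submean inequality gives $u^*\leq u$. It also gives condition (ii) with $a_0=u(x_0)$, wherever this value is finite.

(1) Since $u\in W^{1,1}_{loc}$, it is differentiable in the $L^1$ sense at almost every $x_0$. At such a point, the submean inequality on the ball of center $x_0+y$ and radius $|y|$ gives
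\[
u(x_0+y)\leq u(x_0)+\Re(\xi_0\cdot y)+o(|y|)
\]
for some $\xi_0$. This is condition (i) with $K=\{0\}$. By Lemma~\ref{lem:saddles}(3), we may also assume that $x_0$ is non-resonant and that all saddles over $x_0$ are simple.

Both parts of Theorem~\ref{th:local} now apply. On a ball around $x_0$, suitable branches of $\hbar\log Z$ converge to a primitive $-S_*$ of $\xi(x)\cdot dx$. The union of these balls is open and has full measure.

(2) Normalize $q$ so that $q(x_0)=u(x_0)$, and extend it holomorphically in the $2n$ position coordinates $x''$. For each fixed $\theta$, apply Lemma~\ref{lem:harm} to the single function $u-\Re q$ of $x''$. This gives $u\leq\Re q+L|\Im x''|$ near $x_0$. Hence condition (i) holds, where $\Re(\xi_0\cdot dx)=d\Re q(x_0)$ and $K$ is the ball of radius $L$ of imaginary covectors in the variables $x''$. For $\eta\in K$, the form $\Re(\eta\cdot dx)$ vanishes on $\cX$. The first part of Theorem~\ref{th:local} gives the claim.
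\end{proof}

\begin{rema}[Beyond the region $\mathcal V$]
Theorem~\ref{th:complex} is weaker than Theorem~\ref{th:main} in three ways. It does not show that $u$ is independent of the subsequence. It identifies neither the dominant saddle nor the additive constant in its action. Its null set is measured in $\C^d$, so on $\cX$ itself we obtain only statement (2). Both theorems concern the leading exponential order; we do not compute the one-loop factor.
\end{rema}

\appendix
\section{Gaussian estimates}\label{app:gauss}

\begin{proof}[Proof of Lemma~\ref{lem:neg}]
Bounds of this kind appear in \cite{LRV}. We use a convexity argument that goes back to Talagrand's work on spin glasses.

Write $X_m=\sum g_ie_i$, where the $g_i$ are independent standard Gaussian variables and the $e_i$ are smooth with zero $m$-average. Let $G$ be the covariance, and let $M$ be the chaos measure whose total mass is $\mathsf M$. Since $\iint G\,dm\,dm=0$,
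\[
\E(\mathsf M-1)^2=\iint(e^{\gamma^2G}-1)\,dm\,dm\leq C\gamma^4,\qquad\E\sum_i\Big(\int e_i\,dM\Big)^2=\iint Ge^{\gamma^2G}dm\,dm\leq C\gamma^2 .
\]
The same bounds hold for the conditional expectations given $g=(g_1,\dots,g_k)$. Let $\mathsf M_k$ be the corresponding total mass.

By the Paley--Zygmund and Chebyshev inequalities, there is a set $\Omega\subset\R^k$ of Gaussian measure at least $1/C$ on which $\log\mathsf M_k\geq-C\gamma^2$ and $|\nabla_g\log\mathsf M_k|\leq C\gamma^2$. The function $\log\mathsf M_k$ is convex in $g$. So everywhere
\[
\log\mathsf M_k\geq-C\gamma^2\big(1+\operatorname{dist}(g,\Omega)\big).
\]
By Gaussian concentration, this distance has exponential moments of all orders, uniformly in $k$. Fatou's lemma concludes the proof.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:trace}]
For data on the $n$ circles, let $\mathcal E_\Sigma$ and $\mathcal E_D$ be the Dirichlet energies of the harmonic extensions to $\Sigma$ and to $\bigcup D_j$. The law of $\operatorname{tr}(X_m+c)$ under $dc\otimes\mathbb P$ is the Gaussian measure with action $(\mathcal E_\Sigma+\mathcal E_D)/4\pi$. The measure defining $\cH^{\otimes n}$ has action $2\mathcal E_D/4\pi$. In both cases the null directions carry Lebesgue measure.

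The two Dirichlet-to-Neumann maps differ by a smoothing operator; see \cite{GKRV2}. Hence the first measure has density $\varrho=Ce^{-(\mathcal E_\Sigma-\mathcal E_D)/4\pi}$ with respect to the second, and $\varrho$ does not depend on $c$. By the trace theorem, $\mathcal E_D\leq C\mathcal E_\Sigma$. So for small $\epsilon$ the form $(2+\epsilon)\mathcal E_\Sigma-\epsilon\mathcal E_D$ is coercive modulo global constants, which means that $\E[\varrho^{1+\epsilon}]<\infty$. These forms depend continuously on the maps $f_j$, so the bound is locally uniform.

By Cauchy--Schwarz, the integral in the lemma is at most
\[
\Big(\int_\R\E\big[|F|^2\varrho^{-1}\big]dc\Big)^{1/2}\,\E\Big[\varrho\int_\R W^2dc\Big]^{1/2}=\|F\|\ \E\Big[\varrho\int_\R W^2dc\Big]^{1/2}.
\]
It remains to apply H\"older's inequality.
\end{proof}

\section{Proof of the a priori bound}\label{app:apriori}
We prove Proposition~\ref{prop:apriori} for $Z$. The case of $Y$ follows, because $N(1+2\hbar)Y$ is the function $Z$ for $n+1$ points with the extra weight $\theta=1+2\hbar$, and $N(1+2\hbar)\geq e^{-C/\hbar}$. The discs $D_j$ are now small and round.

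\subsection{The amplitude}
Suppose that $\beta_j\geq0$ and $\gamma\sum\beta_j\leq2(n-2)-\delta$ for a fixed $\delta>0$. We claim that $\cA$ has norm at most $e^{C/\hbar}$ on $\bigotimes\cH_{\beta_j}$. Splitting according to the signs of the $c_j$, it suffices to bound \eqref{eq:amp} for $F\in\cH^{\otimes n}$ and all such $\beta$.

In \eqref{eq:LF}, take $m$ uniform on a ball inside $\Sigma$. Then $a\asymp1/\gamma$, the deterministic factors are at most $e^{C/\hbar}$, and $M_\phi(\Sigma)\geq C^{-1}e^{\gamma c}\mathsf M$. The fields $\phi_j$ are the traces of $X_m+c+k$, where $k$ is a smooth function that vanishes on the ball and has Dirichlet energy $O(1/\hbar)$.

The Cameron--Martin formula removes $k$ and produces a density $\mathsf D$, each of whose moments is at most $e^{C/\hbar}$. Apply Lemma~\ref{lem:trace} with $W=\mathsf D\exp(ac-C^{-1}\mu e^{\gamma c}\mathsf M)$. Since $\int W^2dc\leq e^{C/\hbar}\mathsf D^2\mathsf M^{-2a/\gamma}$, Lemma~\ref{lem:neg} proves the claim.

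Together with (H2) and \eqref{eq:glue}, this gives the holomorphic continuation of $Z$ to $\cT$.

\subsection{Complex weights}
Let $\sigma=Q-\alpha$ satisfy $\sigma_1=\Re\sigma>0$ and $|\sigma|\leq C/\gamma$. Put $\mathbf L=\mathbf H-Q^2/2$. On the form domain of $\mathbf L$, define
\[
\mathbf L_\beta=e^{\beta c}\,\mathbf L\,e^{-\beta c}=\mathbf L+\beta\partial_c-\beta^2/2 .
\]
For $0\leq\beta<\sigma_1$ and real $k$,
\[
\Re\big[\bar\sigma(k^2+2i\beta k-\beta^2+\sigma^2)\big]=\sigma_1(k^2-\beta^2+|\sigma|^2)+2\beta k\Im\sigma\geq(\sigma_1-\beta)(k^2+|\sigma|^2).
\]
Take the Fourier transform in $c$ in the kinetic term, and use that the other terms of $\mathbf L$ are nonnegative. This gives
\begin{equation}\label{eq:coercive}
\Re\big[\bar\sigma\langle(\mathbf L_\beta+\sigma^2/2)G,G\rangle\big]\geq(\sigma_1-\beta)\,\langle(\mathbf L+|\sigma|^2/2)G,G\rangle .
\end{equation}

Let $G_\beta=e^{\beta c}(\mathbf L+\sigma^2/2)(\chi e^{-\sigma c})$. It is the sum of a smooth function supported in $[-1,0]$ and of $\mu e^{\gamma c}\mathsf V\chi e^{(\beta-\sigma)c}$. By Cauchy--Schwarz, it lies in the dual of the form domain when $\beta>\sigma_1-\gamma/2$. By \eqref{eq:coercive} and the Lax--Milgram lemma, we can therefore define
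\[
\chi e^{-\sigma c}-e^{-\beta c}(\mathbf L_\beta+\sigma^2/2)^{-1}G_\beta .
\]
This expression is holomorphic in $(\sigma,\beta)$, and it is unchanged by imaginary translations of $\beta$. So it does not depend on $\beta$. By (H3) and (H2), it equals $\Psi_\alpha$. The choice $\beta=(\sigma_1-\gamma/4)^+$ gives
\[
\|\Psi_\alpha\|_{\cH_{\sigma_1+1}}\leq e^{C/\hbar}(1+\sigma_1^{-3}).
\]

For bounded $\theta$ with $\Re\theta\geq0$ we also have $|N(\theta)|\leq e^{C/\hbar}/|\theta|$. Using evenness, we get $|Z|\leq e^{C/\hbar}\prod_j|\Re\theta_j|^{-4}$ on compact subsets of $\cX$. The function $\log|\Re\theta_j|$ is locally integrable, so the submean inequality for $\log|Z|$ gives $|Z|\leq e^{C/\hbar}$.

\subsection{Complex positions}
Take $\theta\in[\frac18,\frac14]^n$, so that $\sigma$ is real. Choose affine maps $f_j$ such that the given points are $f_j(\frac1{2e})$. Dropping the interaction in the definition of $\Psi_\alpha^{1/2}$ shows that its norm in $\cH_{\sigma+1}$ is at most $e^{C/\hbar}$.

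Let $(t,\vartheta)$ lie in a small fixed complex neighborhood of $(1,0)$. Since $|\Pi|\leq\mathbf P$, the forms $t\mathbf L_\beta-i\vartheta\Pi$ are closed and sectorial. They have a common domain, and their real part is at least $-C(1+|\beta|^2)$. By \cite[Chapter IX]{Ka}, the operators $\exp(-t\mathbf L_\beta+i\vartheta\Pi)$ are holomorphic in $(t,\vartheta,\beta)$, with norm at most $e^{C(1+|\beta|^2)}$.

For imaginary $\beta$ these operators are the conjugates of $\exp(-t\mathbf L+i\vartheta\Pi)$ by $e^{\beta c}$. Testing against functions with compact support in $c$ extends this to all $\beta$. Hence $e^{-t\mathbf H+i\vartheta\Pi}$ acts holomorphically on $\cH_{\sigma+1}$, with norm at most $e^{C/\hbar}$. By (H1) and \eqref{eq:glue}, $Z$ extends to a fixed complex neighborhood of the given positions, with the bound $e^{C/\hbar}$.

\subsection{Joint continuation}
We use the cross theorem of Bernstein and Siciak \cite[Chapter 5]{JP}. Let $\Omega_1,\Omega_2$ be bounded convex domains, and let $I_1,I_2$ be real open cubes in them. A bounded separately holomorphic function on $(\Omega_1\times I_2)\cup(I_1\times\Omega_2)$ extends holomorphically, with the same bound, to a neighborhood of this set that depends only on the four sets.

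Take for $\Omega_1\Subset\cT$ a convex domain containing the given compact set and $I_1=(\frac18,\frac14)^n$. Take for $\Omega_2$ a small polydisc of positions, and for $I_2$ its real part. This completes the proof of Proposition~\ref{prop:apriori}.\qed

\begin{thebibliography}{GKRV2}

\bibitem[BGKRV]{BGKRV} G. Baverez, C. Guillarmou, A. Kupiainen, R. Rhodes, V. Vargas, \emph{The Virasoro structure and the scattering matrix for Liouville conformal field theory}, Probab. Math. Phys. 5 (2024); arXiv:2204.02745.

\bibitem[Ce]{Ce} B. Cercl\'e, \emph{Around the semi-classical limit of boundary Liouville conformal field theory}, arXiv:2512.01430.

\bibitem[DGP]{DGP} H. Desiraju, P. Ghosal, A. Prokhorov, \emph{Proof of Zamolodchikov conjecture for semi-classical conformal blocks on the torus}, arXiv:2407.05839.

\bibitem[DKRV]{DKRV} F. David, A. Kupiainen, R. Rhodes, V. Vargas, \emph{Liouville quantum gravity on the Riemann sphere}, Comm. Math. Phys. 342 (2016).

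\bibitem[EFK]{EFK} P. Etingof, E. Frenkel, D. Kazhdan, \emph{An analytic version of the Langlands correspondence for complex curves}, arXiv:1908.09677.

\bibitem[Fa]{Fa} G. Faltings, \emph{Real projective structures on Riemann surfaces}, Compositio Math. 48 (1983).

\bibitem[GKRV1]{GKRV1} C. Guillarmou, A. Kupiainen, R. Rhodes, V. Vargas, \emph{Conformal bootstrap in Liouville theory}, Acta Math. 233 (2024); arXiv:2005.11530.

\bibitem[GKRV2]{GKRV2} C. Guillarmou, A. Kupiainen, R. Rhodes, V. Vargas, \emph{Segal's axioms and bootstrap for Liouville theory}, arXiv:2112.14859.

\bibitem[GT]{GT} D. Gaiotto, J. Teschner, \emph{Quantum analytic Langlands correspondence}, arXiv:2402.00494.

\bibitem[He]{He} D. Hejhal, \emph{Monodromy groups and linearly polymorphic functions}, Acta Math. 135 (1975).

\bibitem[HJ1]{HJ1} L. Hadasz, Z. Jask\'olski, \emph{Polyakov conjecture for hyperbolic singularities}, Phys. Lett. B 574 (2003).

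\bibitem[HJ2]{HJ2} L. Hadasz, Z. Jask\'olski, \emph{Classical Liouville action on the sphere with three hyperbolic singularities}, arXiv:hep-th/0309267.

\bibitem[HMW]{HMW} D. Harlow, J. Maltz, E. Witten, \emph{Analytic continuation of Liouville theory}, JHEP 12 (2011), 071.

\bibitem[H\"o]{Ho} L. H\"ormander, \emph{An introduction to complex analysis in several variables}, 3rd ed., North-Holland, 1990.

\bibitem[Hu]{Hu} Y. Huang, \emph{Path integral approach to analytic continuation of Liouville theory: the pencil region}, arXiv preprint, September 2018.

\bibitem[JP]{JP} M. Jarnicki, P. Pflug, \emph{Separately analytic functions}, European Mathematical Society, 2011.

\bibitem[Ka]{Ka} T. Kato, \emph{Perturbation theory for linear operators}, 2nd ed., Springer, 1976.

\bibitem[KRV1]{KRV1} A. Kupiainen, R. Rhodes, V. Vargas, \emph{Local conformal structure of Liouville quantum gravity}, Comm. Math. Phys. 371 (2019).

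\bibitem[KRV2]{KRV2} A. Kupiainen, R. Rhodes, V. Vargas, \emph{Integrability of Liouville theory: proof of the DOZZ formula}, Ann. of Math. 191 (2020).

\bibitem[LRV]{LRV} H. Lacoin, R. Rhodes, V. Vargas, \emph{The semiclassical limit of Liouville conformal field theory}, arXiv:1903.08883.

\bibitem[Mo]{Mo} G. Mondello, \emph{Riemann surfaces with boundary and natural triangulations of the Teichm\"uller space}, J. Eur. Math. Soc. 13 (2011); arXiv:0804.0605.

\bibitem[Se]{Se} N. Seiberg, \emph{Notes on quantum Liouville theory and quantum gravity}, Progr. Theoret. Phys. Suppl. 102 (1990).

\bibitem[ZZ]{ZZ} A. Zamolodchikov, Al. Zamolodchikov, \emph{Conformal bootstrap in Liouville field theory}, Nuclear Phys. B 477 (1996).

\end{thebibliography}

\end{document}
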